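\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\hb}{\hbar}
\newcommand{\eps}{\varepsilon}
\newcommand{\eTF}{e_{\rm TF}}
\newcommand{\exc}{e_{\rm xc}}
\newcommand{\esc}{e_{\rm sc}}
\newcommand{\Eaf}{E^{\rm af}}
\newcommand{\cE}{\mathcal E^{\rm af}}
\newcommand{\gt}{\widetilde\gamma}
\newcommand{\Emp}{{\rm Emp}}
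\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bH}{\mathbb H}
\newcommand{\bB}{\mathbb B}
\newcommand{\HS}{{\rm HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Almost fermionic anyons beyond Thomas-Fermi theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ trapped anyons in the almost fermionic regime of Girardot and Rougerie. We show that Thomas-Fermi theory gives the ground state energy per particle up to an error $O(1/N)$, uniformly in the radius of the flux tubes, point-like anyons included. This rate is optimal. We also compute the next term. The total energy equals the average-field energy plus an explicit exchange-correlation energy, up to $o(1)$. When periodic classical orbits have measure zero, this gives a two-term expansion in closed form whose second term depends on the statistics. The proof combines a localization in configuration space, sharp semi-classical estimates for Lipschitz magnetic fields and a particle-hole analysis of short-range correlations.
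\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Model and main results}

\subsection{Introduction}

Identical particles in the plane may acquire any phase when they are exchanged. Such anyons can be represented as fermions carrying a magnetic flux. Following Girardot and Rougerie~\cite{GR1}, we study
\begin{equation}
H_N^R=\sum_{j=1}^N\big(D_j^2+V(x_j)\big),\qquad
D_j=-i\hb\nabla_j+A_e(x_j)+\alpha\sum_{k\ne j}K_R(x_j-x_k)
\end{equation}
on $L^2_{\rm asym}(\R^{2N})$, in the regime
\begin{equation}\label{regime}
\hb=N^{-1/2},\qquad \alpha=\beta/N,\qquad \beta\in\R\text{ fixed}.
\end{equation}
The flux is smeared over a length $R$ by a radial probability density $\chi\in C_c^\infty(\R^2)$:
\[
K_R(x)=\nabla^\perp w_R(x)=m\Big(\frac{|x|}R\Big)\frac{x^\perp}{|x|^2},\qquad
w_R=\log|\cdot|*\chi_R,\qquad m(t)=\int_{|y|\le t}\chi,
\]
with $\chi_R=R^{-2}\chi(\cdot/R)$. Ideal anyons correspond to $R=0$, $m\equiv1$ and the Friedrichs extension. In all cases the ground state energy $E^R(N)$ is the infimum of the quadratic form over normalized antisymmetric $H^1$ functions. For $R=0$ this holds because of the Hardy inequality~\eqref{hardy} and the density in $H^1$ of functions vanishing near the coincidence set.

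Let $\rho=(\lambda-V)_+/4\pi$, with $\lambda$ fixed by $\int\rho=1$, be the Thomas-Fermi density, and let $\eTF=\int(2\pi\rho^2+V\rho)$. The main theorem of~\cite{GR1} states that
\begin{equation}\label{old}
E^R(N)=N\eTF+o(N)
\end{equation}
if $R=N^{-\eta}$ with $0<\eta<1/4$. The range was enlarged to $\eta<1/3$ in~\cite{Gir}, using the Lieb-Thirring inequality of~\cite{GR2}. These radii are much larger than the inter-particle distance $N^{-1/2}$, and smaller ones are asked for in~\cite[Remark~1.2]{GR1}. For ideal anyons in a box, the leading order follows from the continuity theorem recently proved by Ataei, Fournais and Solovej~\cite{AFS}.

The leading term in~\eqref{old} is that of free fermions. The effect of the statistics on the energy has been studied by formal perturbation theory~\cite{CS,DO} and within the Hartree approximation~\cite{LLR}. Here we remove the restriction on $R$, obtain the optimal remainder in~\eqref{old}, and identify the first term that depends on $\beta$.

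\subsection{Ideal and extended anyons: energy expansion}

\begin{assumption}[\textbf{External potentials}]\label{hyp}\mbox{}\\
We have $A_e\in W^{2,\infty}(\R^2)$, and $V\ge c|x|^q-C$, $|\nabla V|\le C(1+|x|^{q-1})$ for some $q>1$. Moreover, $A_e$ and $V$ are $C^\infty$.
\end{assumption}

We compare $E^R(N)$ with the average-field (Hartree) energy
\[
\Eaf=\inf_{0\le\gt\le1,\ \Tr\gt=N}\cE[\gt],\qquad
\cE[\gt]=\Tr\big((-i\hb\nabla+A_e+\alpha K_R*\rho_{\gt})^2+V\big)\gt .
\]
The difference involves the mean magnetic field
\[
B=\curl A_e+2\pi\beta\rho
\]
and two functions of a density $\varrho\ge0$ and of a radius $0\le r<\infty$. Set $k_F=\sqrt{4\pi\varrho}$, $g_\varrho(u)=(2\pi)^{-2}\int_{|p|\le k_F}e^{ip\cdot u}dp$ and $\hat w_r(k)=-2\pi\hat\chi(rk)/|k|^2$, where $\hat\chi(0)=1$. Then
\begin{align}
\mathcal X_r(\varrho)&=\int m(|u|/r)\,g_\varrho(u)^2\,du,\\
\mathcal C_r(\varrho)&=\int_{\mathcal P}\frac{(k\cdot k')^2(\hat w_r(k)-\hat w_r(k'))^2-(k\wedge k')^2(\hat w_r(k)+\hat w_r(k'))^2}{2|k\cdot k'|}\,\frac{dp\,dk\,dk'}{(2\pi)^6},\label{Cr}
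\end{align}
with $\mathcal P=\{|p|,|p+k+k'|\le k_F<|p+k|,|p+k'|\}$. We put $\mathcal X_\infty=\mathcal C_\infty=0$. Plancherel's formula and Appendix~\ref{app:C} give
\begin{equation}\label{ideal}
\mathcal X_0(\varrho)=\varrho,\qquad \mathcal C_0(\varrho)=\frac\pi3\varrho^2 .
\end{equation}

\begin{definition}[\textbf{Aperiodicity}]\mbox{}\\
Consider the flow $\dot x=2v$, $\dot v=2Bv^\perp-\nabla V$ on $\Sigma=\{|v|^2+V(x)=\lambda\}$, with the Liouville measure $dx\,d\vartheta$, where $v=\sqrt{\lambda-V(x)}\,e^{i\vartheta}$. It is \emph{aperiodic} if its periodic points, equilibria included, have measure zero.
\end{definition}

\begin{theorem}[\textbf{Expansion of the ground state energy}]\label{main}\mbox{}\\
Under Assumption~\ref{hyp} and in the regime~\eqref{regime}, the following holds.
\begin{enumerate}
\item[(i)] There is $C$ such that, for all $N$ and all $0\le R\le1$,
\[
\boxed{|E^R(N)-N\eTF|\le C.}
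\]
\item[(ii)] If $N\to\infty$, $R\to0$ and $R\sqrt N\to r\in[0,\infty]$, then
\[
\boxed{E^R(N)=\Eaf+\exc+o(1),\qquad \exc=\int_{\R^2}\big(\beta^2\mathcal C_r(\rho)-\beta B\,\mathcal X_r(\rho)\big).}
\]
\item[(iii)] If in addition the flow is aperiodic, then
\[
\boxed{E^R(N)=N\eTF+\esc+\exc+o(1),\qquad \esc=\frac1{48\pi}\int_{\{V<\lambda\}}(\Delta V+2B^2).}
\]
\end{enumerate}
\end{theorem}

For $A_e=0$, the constant term in (iii) is
\[
\frac1{48\pi}\int_{\{V<\lambda\}}\Delta V+\beta^2\int\rho^2\times
\begin{cases}-3\pi/2&\text{if }0\le R\ll N^{-1/2},\\ \ \ \pi/6&\text{if }N^{-1/2}\ll R\ll1.\end{cases}
\]
The average-field approximation is thus exact to this order for thick flux tubes. For thin ones it gives the statistical correction the wrong sign.

\begin{remark}[Harmonic trap and optimality]\label{rem:harm}\mbox{}\\
For $V=|x|^2$ and $A_e=0$ the flow is aperiodic for every $\beta\ne0$ (Appendix~\ref{app:harm}). Ideal anyons then have the energy
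\[
E^0(N)=\frac{4\sqrt2}3N+\frac{\sqrt2}6(1-3\beta^2)+o(1).
\]
In particular (i) cannot be improved. For $\beta=0$ all orbits are periodic. Summing the oscillator levels shows that $E^0(N)-N\eTF$ then oscillates between $\sqrt2/12$ and $\sqrt2/3$, so that aperiodicity cannot be dropped from (iii).\hfill$\diamond$
\end{remark}

\begin{corollary}[\textbf{Non-smooth potentials}]\mbox{}\\
Without the last sentence of Assumption~\ref{hyp}, and in particular under the hypotheses of~\cite{GR1}, \eqref{old} holds uniformly in $0\le R\le1$.
\end{corollary}

\begin{proof}
Mollifying at a scale $\tau$ changes $A_e$ by at most $C\tau$ and $V$ by at most $C\tau(V+C)$. The form changes by at most $C\tau(H_N^R+CN)$. Apply (i) and let $\tau\to0$.
\end{proof}

\subsection{Outline and sketch of the proof}

Section~\ref{sec:apriori} excludes configurations in which particles cluster. In Section~\ref{sec:semi} we split the gauge field into a long-range and a short-range part, and study the Fermi sea obtained when the former is frozen. Section~\ref{sec:short} is the core of the paper. It shows that the short-range part shifts the energy by $\exc$, after a unitary transformation. Sections~\ref{sec:upper} and~\ref{sec:lower} restore the long-range part and give matching upper and lower bounds.

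Several tools are borrowed. Local exclusion is used as in~\cite{LS,GR2}, and the exchange in three moves in Lemma~\ref{lem:excl} is that of Levin and Wen~\cite{LW}. The short-time parametrix and the treatment of long times are classical for smooth fields~\cite{Yaj,DG,HR,Ivr}. A unitary transformation giving a second-order correlation energy was used by Hainzl, Porta and Rexze~\cite{HPR} for regular potentials on a torus. Estimate~\eqref{Xi} is an operator analogue, with a logarithmic loss, of the inequality of~\cite{FLLS}.

It suffices to consider sequences $N\to\infty$ along which $R$ and $R/\hb$ converge. If $R\to R_\infty>0$, which matters only for (i), we replace $\rho$ by $\chi_{R_\infty}*\rho$ in the definition of $B$. We often use that $K_R$ is odd and divergence free, with $|\partial^\nu K_R|\le C_\nu|x|^{-1-|\nu|}$ uniformly in $R$. States are normalized and may be mixed, in which case $\|Y\Psi\|^2$ means $\av{Y^*Y}$.

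\section{A priori estimates}\label{sec:apriori}

\subsection{Exclusion of clusters}

\begin{lemma}[\textbf{Local exclusion}]\label{lem:excl}\mbox{}\\
Let $|\alpha|/\hb$ be small enough. Then $n\ge2$ anyons in a Neumann square of side $t$, with any external vector potential in $L^{3/2}$, have kinetic energy at least $c\hb^2n/t^2$. The constant $c>0$ is universal.
\end{lemma}

\begin{proof}
Freezing all particles but two and scaling, we may assume $n=2$ and $\hb=t=1$. Let $A'$ be the external potential and $D_j'=-i\nabla_j+A'(x_j)$. For smooth $\Psi$ and a point $o$ of the square, let $\Psi_o(x,y)=\exp(i\int_o^xA'+i\int_o^yA')\Psi(x,y)$, with integrals along segments. This function is antisymmetric, and
\[
|\Psi_o(x,y)-\Psi_o(z,y)|\le\int_{[o,x]\cup[o,z]}|D_1'\Psi(\cdot,y)|.
\]
Use this along $(x,y)\to(z,y)\to(z,x)\to(y,x)$ and integrate over $o,x,y,z$. We get
\[
\|\Psi\|_1\le C\|D_1'\Psi\|_1\le C\|D_1\Psi\|_2+C|\alpha|\|\Psi\|_3,
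\]
which extends to $H^1$ by density. The diamagnetic and Poincar\'e-Sobolev inequalities give $\|\Psi\|_3\le C\|\Psi\|_1+C\|D_1\Psi\|_2$. Hence $\|\Psi\|_2\le C\|D_1\Psi\|_2$ for small $\alpha$.
\end{proof}

We call $X=(x_1,\dots,x_N)$ \emph{sparse} if each disc of radius $s\ge\hb^{5/4}$ contains at most $C_0sN$ particles, with $C_0$ a large fixed constant. A state is sparse if it is supported on such configurations.

\begin{lemma}[\textbf{Localization to sparse states}]\label{lem:sparse}\mbox{}\\
There are symmetric Lipschitz functions $\Theta_0,\Theta_1\ge0$ such that $\Theta_0^2+\Theta_1^2=1$, $\hb^2|\nabla\Theta_i|^2\le C\hb^{1/4}$, and $\Theta_0$ is supported on sparse configurations. States supported in $\{\Theta_1>0\}$ have energy at least $N(\eTF+1)$, both for $H_N^R$ and for free fermions in the trap $V$ with any bounded vector potential.
\end{lemma}

\begin{proof}
With $\phi(x)=\min(1,(2-|x|)_+)$, let
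\[
\mathcal M(X)=\sup_{y\in\R^2,\ s\ge\hb^{5/4}}\frac1{sN}\sum_j\phi\Big(\frac{x_j-y}s\Big).
\]
Then $|\nabla\mathcal M|^2\le C\mathcal M\hb^{-15/4}/N$. Take for $\Theta_0$ a function of $\mathcal M$, equal to $1$ for $\mathcal M\le M$ and to $0$ for $\mathcal M\ge2M$.

If $\mathcal M>M$, some dyadic square of side $s\ge\hb^{5/4}$ contains $n\ge cMsN$ particles. The configurations with this property form a union of dyadic cubes of $\R^{2N}$, each having the property at its own scale $s\le1$. The maximal such cubes are disjoint. In each of them, cut the crowded square into between $n/8$ and $n/2$ equal squares. At least $n/2$ particles are not alone in their square. Neumann bracketing and Lemma~\ref{lem:excl} give a kinetic energy at least $c\hb^2n^2/s^2\ge cM^2N$. Choose $M$ large.
\end{proof}

\subsection{Convergence of the empirical measure}

Let $n_j(s)$ be the number of other particles within distance $s$ of $x_j$. For antisymmetric $\Psi$,
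\begin{gather}
\sum_j\av{n_j(s)}\le Cs^2\sum_j\|\nabla_j\Psi\|^2,\label{pairs}\\
\sum_j\Big\|\sum_{k\ne j}\frac{\one(|x_j-x_k|\le s)}{|x_j-x_k|}\Psi\Big\|^2\le C\sum_j\|n_j(2s)\nabla_j\Psi\|^2.\label{hardy}
\end{gather}
For~\eqref{pairs}, note that $n$ fermions in a Neumann square of side $3s$ have energy at least $cn(n-1)/s^2$, and average over grids. For~\eqref{hardy}, bound the square of the sum by $n_j(s)$ times the sum of the squares. In the term $k$, bound $n_j(s)$ by one plus the number of third particles within $3s/2$ of $(x_j+x_k)/2$. This weight is at most $\min(n_j(2s),n_k(2s))$ and does not depend on $u=x_j-x_k$. As $\Psi$ is odd in $u$, we have $\int|\Psi|^2/|u|^2\le\int|\nabla_u\Psi|^2$ on every circle around $u=0$, and~\eqref{hardy} follows.

Write $\Emp=N^{-1}\sum_j\delta_{x_j}$ and $d(\nu)=\sup\{|\int\phi\,(\nu-\rho)|:\ |\phi|,|\nabla\phi|\le1\}$.

\begin{proposition}[\textbf{Rough lower bound}]\label{pro:rough}\mbox{}\\
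If $\Psi$ is sparse and $\av{H_N^R}\le N(\eTF+1)$, then
\[
\av{H_N^R}\ge N\big(\eTF+c\av{d(\Emp)^2}-C\hb^{1/9}\big).
\]
If $\cE[\gt]\le N\eTF+C$, then $\|\rho_{\gt}\|_2\le CN$ and $d(\rho_{\gt}/N)\le\hb^{1/20}$ for large $N$.
\end{proposition}

\begin{proof}
Split $K_R$ smoothly at the distance $\hb^{1/4}$, and let $T_0=\hb^2\sum_j\|\nabla_j\Psi\|^2$. A dyadic scale $s\ge\hb^{5/4}$ contributes at most $Cn_j(s)/(Ns)\le C$ to the vector potential at $x_j$. The far part is therefore $O(\log N)$. By~\eqref{pairs}, the scale $s$ has squared norm at most $CsT_0$ on $\Psi$, after summing over $j$. By~\eqref{hardy}, the scales below $\hb^{5/4}$ have squared norm at most $C\hb^{1/2}T_0$. The near part thus has norm at most $C\hb^{1/8}\sqrt{T_0}$. It follows that $T_0\le CN\log^2N$, and that removing the near part costs $O(N\hb^{1/9})$.

Now tile the plane by squares of side $\hb^{3/4}$ and assign each particle to a square. On the resulting cell of $\R^{2N}$, the remaining vector potential at $x_j$ is within $C\hb^{1/4}$ of a constant depending only on the square of $x_j$. We gauge these constants away. Since $n$ fermions in the unit Neumann square have energy at least $2\pi n^2-Cn^{3/2}$, we obtain
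\[
\av{H_N^R}\ge N\Big\langle\int2\pi\rho_X^2+\widetilde V\rho_X\Big\rangle-CN\hb^{1/9}.
\]
Here $\rho_X$ is the average of $\Emp$ over each square and $\widetilde V=\min(V,\lambda+1)$. The integral equals
$\eTF+2\pi\|\rho_X-\rho\|_2^2+\int(\widetilde V-\lambda)_+\rho_X\ge\eTF+c\|\rho_X-\rho\|_1^2$, which proves the first claim.

For $\gt$, the $L^2$ bound is the magnetic Lieb-Thirring inequality~\cite[Theorem~4.3]{LieSei}. By Young's inequality, the near part $a$ of the mean field satisfies $\int|a|^2\rho_{\gt}\le CN\hb^{1/4}$. Apply the previous paragraph to a mixed state with density matrix $\gt$, and use the convexity of $d$.
\end{proof}

\section{Semi-classical limit in a frozen field}\label{sec:semi}

\subsection{Splitting of the gauge field}\label{sec:split}

Fix a large disc $\cD$ containing $\{V\le\lambda+3\}$. Let $\zeta$ be a smooth radial cutoff, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Choose $\ell\asymp\hb^{1/400}$ such that $\ell/\hb$ is a power of $2$, and write
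\[
K_R=K+G,\qquad K=\zeta(\cdot/\ell)K_R,\qquad F[\nu]=\beta G*(\nu-\rho).
\]
For probability measures $\nu$ we have $\|F[\nu]\|_{C^k}\le C_k\ell^{-k-2}d(\nu)$. Cut $F[\nu]$ off smoothly outside a neighborhood of $\cD$, expand it in a real Fourier series on a large square, and keep the frequencies below $\ell^{-2}$. This gives
\[
F[\nu]=\sum_{m\le C\ell^{-4}}c_m[\nu]\,e_m+F'[\nu].
\]
The $e_m$ are trigonometric vector fields times a fixed cutoff equal to $1$ on $\cD$. The $c_m$ are affine in $\nu$, with $|c_m[\nu]|\le C\ell^{-2}d(\nu)$ and $|\nabla_jc_m[\Emp]|\le C\ell^{-2}/N$.

Set $\eps=\hb^{9/20}$. We call a sequence of vector fields $\xi$ \emph{admissible} if they are supported in a fixed compact set and $\|\xi\|_{C^k}\le C_k\hb^{1/100}\eps^{-(k-2)_+}$ for all $k$. If $d(\nu)\le2\hb^{1/20}$ and $|y_m-c_m[\nu]|\le\hb^{3/2}$ for all $m$, then
\begin{equation}\label{adm}
\sum_my_me_m\text{ is admissible},\qquad |F'[\nu]|\le\hb^{1/40}\one_{\cD^c}+\hb^{10}.
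\end{equation}

The function $\rho$ is Lipschitz and semiconvex, so $\nabla\rho\in BV\cap L^\infty$ and $\rho\in H^{4/3}$. Hence $\rho_\eps=\zeta(-i\eps\nabla)\rho$ satisfies $\|K_R*(\rho-\rho_\eps)\|_2\le C\eps^{7/3}=C\hb^{21/20}$ and $\|K_R*(\rho-\rho_\eps)\|_\infty\le C\eps$. For admissible $\xi$ we define
\[
A=A_e+\beta K_R*\rho_\eps+\xi,\qquad p_A=-i\hb\nabla+A,\qquad h=p_A^2+V.
\]
Note that $\curl A\to B$ uniformly. Let $\gamma$ be a projection on $N$ lowest eigenfunctions of $h$, and $\mu$ the $N$-th eigenvalue. With
\begin{align*}
\cA_j&=\alpha\sum_{k\ne j}K(x_j-x_k)-\alpha K*\rho_\gamma(x_j),\\
a_*&=\beta K*(\rho_\gamma/N-\rho)+\beta K_R*(\rho-\rho_\eps),
\end{align*}
we have the two identities
\begin{gather}
D_j=p_{A,j}+\cA_j+(a_*+F[\Emp]-\xi)(x_j),\label{split}\\
-i\hb\nabla+A_e+\alpha K_R*\rho_{\gt}=p_A+\alpha K*(\rho_{\gt}-\rho_\gamma)+a_*+F[\rho_{\gt}/N]-\xi.\label{splitH}
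\end{gather}

\subsection{Estimates on the Fermi sea}

\begin{proposition}[\textbf{Sharp semi-classical estimates}]\label{pro:semi}\mbox{}\\
For every admissible sequence $\xi$ the following holds.
\begin{enumerate}
\item[(a)] If $\mu'\le\lambda+1$ and $P=\one(|h-\mu'|\le\hb)$, then $P(x,x)+(p_APp_A)(x,x)\le CN\hb e^{-|x|}$. Outside $\cD$ the bound is $O(\hb^\infty)e^{-|x|}$.
\item[(b)] $J(x):=(p_A\gamma)(x,x)$ satisfies $|J(x)|\le CN\hb e^{-|x|}$.
\item[(c)] If $\phi$ is supported in $|x-x_0|\le2s\le2$, with $|\phi|\le s^{-1}$ and $|\nabla\phi|\le s^{-2}$, then $|\int\phi\,(\rho_\gamma/N-\rho)|\le C\hb\sqrt s\,e^{-|x_0|}$.
\item[(d)] $\mu=\lambda+O(\hb)$ and $\Tr h\gamma=N\eTF+O(1)$.
\item[(e)] If the flow is aperiodic, then $\Tr h\gamma=N\eTF+\esc+o(1)$, and $\int\phi\,(\rho_\gamma/N-\rho)=o(\hb)$ for each $\phi\in C_c^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Agmon's estimate and elliptic regularity, eigenfunctions below $\lambda+2$ and their gradients are $O(\hb^\infty)e^{-|x|}$ outside $\cD$. We may thus keep $x$ in a compact set. The diamagnetic bound on the heat kernel gives
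\begin{equation}\label{heat}
\one(h\le E)(x,x)\le CN(1+|E|),\qquad \Tr\one(h\le E)\le CN(1+|E|)^C,
\end{equation}
so that the tails of rapidly decaying functions of $(h-\mu')/\hb$ are negligible.

We use the notation of Appendix~\ref{app:par}. Let $\hat f\in C_c^\infty(-t_0,t_0)$ with $\int f=1$. Let $f_0=\hb^{-1}f(\cdot/\hb)$, and let $f_k$ be its $k$-th primitive vanishing at $-\infty$. Lemma~\ref{lem:par} gives, up to $O(\hb^{10})$,
\begin{equation}\label{diag}
f_k(\mu'-h)(x,x)=\frac N{8\pi^2\hb}\int\hat f(t)\Big(\frac{\hb}{i(t-i0)}\Big)^{k+1}e^{it(\mu'-\Phi(t,x))/\hb}a(t,x,x)\,dt .
\end{equation}
Indeed, for $k\ge1$ we integrate in $\mu'$ from $\min V-1$. There both sides are negligible: use the phase as a new time variable, and recall that the Fourier transform of $(t-i0)^{-k-1}$ lives on a half-line. If $\Phi$ and $a$ are replaced by $V$ and $1$, the right side becomes $\frac N{4\pi}f_{k+1}(\mu'-V)$.

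\medskip\noindent\textbf{Proof of (a) and (b).}
If $c$ is supported in $[-t_0,t_0]$, with $|c(0)|\le C$ and $|c(t)-c(0)|\le C|t|$, then
\begin{equation}\label{vdc}
\Big|\int\frac{c(t)}{t-i0}e^{it(\mu'-\Phi)/\hb}dt\Big|\le C.
\end{equation}
It suffices to check this for constant $c$. Let $t_*^3=\hb/|\nabla V(x)|^2$. For $|t|\le t_*$, replacing $\Phi$ by $V$ costs $O(1)$ and leaves a Dirichlet integral. For $|t|\asymp2^jt_*$, we have $|\partial_t^2(t\Phi)|\asymp|t||\nabla V|^2$ by~\eqref{energy}, and van der Corput's lemma gives $O(2^{-3j/2})$.

With $k=0$ and $f\ge0$ positive on $[-1,1]$, this bounds $P(x,x)$. Elliptic regularity at the scale $\hb$ completes (a). If $p_A$ is applied before restricting to the diagonal, the amplitude in~\eqref{diag} becomes $\frac12v_1a-i\hb\nabla_xa=t\,c(t)$, with $c$ as in~\eqref{vdc}. Hence $(p_Af_1(\mu'-h))(x,x)=O(N\hb)$. By (a), replacing $f_1(\mu'-h)$ by the sharp projection costs $O(N\hb)$ when $\mu'\le\lambda+1/2$. This gives (b), once we know that $\mu\to\lambda$.

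\medskip\noindent\textbf{Proof of (c) and (d).}
Multiply~\eqref{diag} by $\phi(x)$, integrate, and change variables to $z=\kappa_t(x)$. By~\eqref{kappa} and~\eqref{adiag}, the phase becomes $t(\mu'-V(z))/\hb$ and the amplitude becomes
\begin{equation}\label{amp}
\phi(\kappa_t^{-1}z)\Big(1+\frac{t^2}{12}\big(\Delta V+2(\curl A)^2\big)+O(t^3)+\hb\eps^{-2}t^2\cS^0\Big).
\end{equation}
Taking $k=1$ and $\phi=1$ near $\cD$, we get $\Tr\one(h\le\mu')=\frac N{4\pi}\int(\mu'-V)_++O(N\hb)$. Thus $\mu=\lambda+O(\hb)$. For $\phi$ as in (c), \eqref{amp} differs from $\phi$ by $O(\min(s,t^2))$ in $L^1$. The error in (c) is therefore at most $C\hb s+C\hb\int\min(s,t^2)t^{-2}dt\le C\hb\sqrt s$.

Now take $k=2$ and $\phi=1$ near $\cD$. Let $0\le\hat f\le1$ be even, equal to $1$ near $0$ and supported in $[-t_1,t_1]$, with $t_1<t_0$. Then
\begin{multline}\label{riesz}
\Tr f_2(\mu'-h)=\frac N{4\pi}\int f_3(\mu'-V)-\frac1{48\pi}\int\big(\Delta V+2(\curl A)^2\big)f_1(\mu'-V)\\
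+O(t_1)+O(\hb\eps^{-2}\log N).
\end{multline}
The moments of $f$ of positive order vanish, so $f_3(e)-e_+^2/2$ is $\hb^2$ times a rapidly decaying function of $e/\hb$. Likewise $e_+-f_2(e)=\hb\Lambda(e/\hb)$, where $\hat\Lambda=(\hat f-1)/t^2$ and $\Lambda$ decays rapidly. By (a), we find $\Tr(\mu'-h)_+=\frac N{8\pi}\int(\mu'-V)_+^2+O(1)$. Then (d) follows from
\[
\Tr h\gamma=\max_{\mu'}\big(\mu'N-\Tr(\mu'-h)_+\big),\qquad
\eTF=\max_{\mu'}\Big(\mu'-\frac1{8\pi}\int(\mu'-V)_+^2\Big),
\]
the maxima being attained at $\mu$ and $\lambda$.

\medskip\noindent\textbf{Proof of (e).}
Let $\mu'\to\lambda$. The set $\{V=\lambda\}$ has measure zero, since almost all its points are equilibria. In view of~\eqref{riesz}, where $t_1$ is arbitrarily small, we must show that $\hb\Tr\Lambda((\mu'-h)/\hb)\to0$. By (a) we may subtract $T^{-1}\Lambda(T\cdot)$ from $\Lambda$, at a cost $O(1/T)$. It is thus enough to prove $\hb\Tr Z\to0$ when $Z=g((\mu'-h)/\hb)$ and $\hat g\in C_c^\infty(\R\setminus\{0\})$.

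First, for $b\in C_c^\infty(\R^4)$ with semi-classical quantization $\hat b$,
\begin{equation}\label{liou}
N^{-1}\Tr\hat b\,f_0(\mu'-h)\to\frac1{8\pi^2}\int_\Sigma b\,dx\,d\vartheta,
\end{equation}
where $v$ corresponds to the momentum $v-\lim A(x)$. Indeed, this trace tests the kernel at the points $(x+\hb u,x)$ against a function decaying rapidly in $u$. The kernel is $O(N)$ by (a), so we may fix $u$. At such points the parametrix is the free propagator times $\exp(-\frac i\hb\int_x^{x+\hb u}A)\,e^{-it\Phi/\hb}(1+t\cS^0)$. After the change of variables $z=\kappa_t(x)$, the term $1$ gives the right side of~\eqref{liou}. In the remainder, the $t$-integral is bounded. It tends to $0$ when $V(z)\ne\lambda$, by one integration by parts away from $t=0$.

The points of $\Sigma$ with a period in $\operatorname{supp}\hat g$ form a compact null set. We can therefore find real $b_0,\dots,b_n\in C_c^\infty$ with $\sum b_i^2=1$ near $\Sigma$ and $\int_\Sigma b_0^2$ arbitrarily small, such that the flow moves $\operatorname{supp}b_i$ off itself for $i\ge1$ and all times in $\operatorname{supp}\hat g$. Eigenfunctions with energy near $\lambda$ concentrate on $\Sigma$, so $\Tr Z=\sum_i\Tr\hat b_iZ\hat b_i+o(1/\hb)$.

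Bounding $|g|$ by a sum of translates of a non-negative $f$, \eqref{liou} gives $\limsup\hb|\Tr\hat b_0Z\hat b_0|\le C_g\int_\Sigma b_0^2$. The classical flow of $h$ belongs to $\cS^1$ and converges to the limiting flow. Since $\eps\gg\sqrt\hb$, the calculus of~\cite[Chapter~7]{DS} applies, and Egorov's theorem holds with an error $o(1)$ in norm. Hence $\|\hat b_iZ\hat b_i\|\to0$ for $i\ge1$. Comparing singular values, $|\Tr\hat b_iZ\hat b_i|\le C\|\hat b_iZ\hat b_i\|^{1/2}\Tr|Z|^{1/2}=o(1/\hb)$. This proves the first claim.

The argument applies equally to $V+\tau\hb\phi$ with $\tau$ fixed. Thus
\[
\Tr(h+\tau\hb\phi)\gamma\ge\lambda N-\Tr(\lambda-h-\tau\hb\phi)_+\ge\Tr h\gamma+\tau\hb N\int\phi\rho-C\tau^2-o(1).
\]
Letting $\tau\to0^\pm$ after $N\to\infty$ gives the second claim.
\end{proof}

Summing (c) over dyadic scales, we obtain, for some $c>0$,
\begin{equation}\label{astar}
\|a_*\|_2\le\hb^{1+c},\qquad\|a_*\|_\infty\le\hb^c,\qquad\|F[\rho_\gamma/N]\|_\infty\le C\hb .
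\end{equation}

\section{Short-range correlations}\label{sec:short}

Fix an admissible sequence $\xi$. Write $\dG(Y)=\sum_jY_j$ and
\[
H^{\rm sr}=\sum_j\big((p_{A,j}+\cA_j)^2+V(x_j)\big),\qquad \bH=\dG(h)-\Tr h\gamma\ge0,\qquad\cH=1+\av\bH .
\]

\begin{proposition}[\textbf{Extraction of the exchange-correlation energy}]\label{pro:short}\mbox{}\\
For large $N$, all sparse states satisfy
\begin{equation}\label{coer}
\sum_j\|\cA_j\Psi\|^2\le C\cH,\qquad\av{H^{\rm sr}}\ge\Tr h\gamma+\cH/2-C.
\end{equation}
For each $\tau>0$ there are unitaries $U$ on $L^2_{\rm asym}(\R^{2N})$ such that, for large $N$ and all sparse states,
\begin{equation}\label{short}
\big|\av{H^{\rm sr}}-\av{U\dG(h)U^*}-\exc\big|\le\tau\cH .
\end{equation}
Moreover $U\bH U^*=\bH+Q+Q^*+e+O(\hb)(\bH+1)$, with $e$ a bounded number. With constants depending on $\tau$, all states and bounded functions $f$ satisfy
\begin{gather}
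\|Q\Psi\|^2+\|Q^*\Psi\|^2+\av{U\bH U^*}+\av{U^*\bH U}\le C\cH,\label{Ubound}\\
\|(U^*\dG(f)U-\dG(f))\Psi\|^2\le C\|f\|_\infty^2\,\cH/\hb .\label{Uf}
\end{gather}
\end{proposition}

In the rest of this section we measure lengths in units of $\hb$. Then $p_A=-i\nabla+A(\hb x)$, the coupling constant is $\theta=\beta\hb$, and the gas has density $O(1)$ in an area $O(N)$. In a sparse configuration, a disc of radius $s\ge\hb^{1/4}$ holds at most $Cs/\hb$ particles. We decompose
\[
K=\sum_{s\le\ell/\hb}K_s,\qquad K_s=\big(\zeta(\cdot/s)-\zeta(2\cdot/s)\big)\nabla^\perp w_{R/\hb},
\]
where, from now on, $s,\delta,\eta$ are powers of $2$ and $K_s$ denotes this dyadic piece. It is odd and divergence free, with $\|K_s\|_\infty\le C/s$, $\|K_s\|_2\le C$ and $\|K_s\|_1\le Cs$.

\subsection{Particles and holes}

Let $\psi(x)$ be the fermionic field, $\psi_-=\gamma\psi$ and $\psi_+=\gamma^\perp\psi$. The letter $c(x)$ stands for any of
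\[
\psi_+(x),\quad p_A\psi_+(x),\quad\psi_-(x)^*,\quad(p_A\psi_-)(x)^*.
\]
These annihilate the Slater determinant $\Omega$ of $\gamma$, and normal ordering refers to them. Let $\cN$ be the number of particles plus holes. Each of these costs the energy $|h-\mu|$ in $\bH$. By Proposition~\ref{pro:semi}(a), at most $CN\delta$ levels have $|h-\mu|\le\delta$, for $\hb\le\delta\le1/2$. Hence
\begin{equation}\label{number}
\cN^2\le CN(\bH+1),\qquad\cN\le C\hb^{-1}(\bH+1).
\end{equation}

Split $c=c_<+c_>$ and $\psi=\psi_<+\psi_>$ at the energy $\lambda+1$, into a \emph{low} and a \emph{high} part. Split further $c_<=\sum_\delta c_\delta$ into the shells $\delta/2<|h-\mu|\le\delta$. The last shell has $\delta\asymp\hb$ and contains all smaller energies. Again by (a), the operator $c_\delta(x)$ has norm at most $C\sqrt\delta$. Define, summing over the four kinds of fields,
\begin{equation}\label{Xi}
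\Xi(x)=\sum_c\Big(\sum_\delta\sqrt\delta\,\|c_\delta(x)\Psi\|+\|c_>(x)\Psi\|\Big),\qquad\text{so that}\quad\int\Xi^2\le C\cH\log N.
\end{equation}
Expand $c(x)c'(y)\Psi$ or $\av{c(x)\Psi,c'(y)\Psi}$ in shells, and bound the factor of lower energy by its norm. All terms except the one with two high factors then sum to at most $C(\Xi(x)+\Xi(y))$.

For two high factors we apply~\eqref{pairs} to the state restricted to the high modes, whose kinetic energy is at most $C\cH$. This gives
\begin{equation}\label{hh}
\iint_{|x-y|\le s}\big(\|\psi_>(x)\psi_>(y)\Psi\|^2+\|\psi_>(x)\psi(y)\Psi\|^2\big)\le Cs^2\cH .
\end{equation}
Consequently, for $s\le C\ell/\hb$,
\begin{equation}\label{cc}
\iint_{|x-y|\le s}\|c(x)c'(y)\Psi\|^2\le
\begin{cases}Cs^2\cH\log N&\text{if no factor contains }p_A,\\ C(1+s)\cH/\hb&\text{if at most one does and $\Psi$ is sparse.}\end{cases}
\end{equation}
For the second line, write $\psi_>(y)=\psi(y)-\psi_<(y)$ and note that the $(N-1)$-particle function $p_A\psi_>(x)\Psi$ is sparse.

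We call vector fields $a_j$, possibly depending on $X$, \emph{negligible} in a sequence of states if
\[
\sum_j\|a_j\Psi\|^2+\Big|\sum_j\av{p_{A,j}\Psi,a_j\Psi}\Big|=o(\cH).
\]
Adding them to $p_{A,j}$ changes the energy by $o(\cH)$. The same holds for $p_{A,j}+\cA_j$ under~\eqref{coer}.

\begin{lemma}[\textbf{Negligible fields}]\label{lem:neg}\mbox{}\\
For every bounded vector field $a$,
\begin{equation}\label{curr}
\|\dG(a\cdot p_A)\Psi\|\le C\hb^{-1}\|a\|_\infty\sqrt{\cH\log N}.
\end{equation}
In the original units, and for any $c>0$, the following fields are negligible:
\begin{enumerate}
\item $a(x_j)$, if $\|a\|_\infty\le\hb^{1+c}$, or if $\|a\|_2\le\hb^{1+c}$ and $\|a\|_\infty\le\hb^c$;
\item $\alpha K*(\rho_\Psi-\rho_\gamma)(x_j)$, if $\|\rho_\Psi\|_2\le CN$;
\item any $a_j(X)$ with $|a_j|\le\hb^c\one_{\cD^c}(x_j)+\hb^{10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $\dG(a\cdot p_A)$ that annihilates a high particle has norm at most $C\|a\|_\infty\sqrt{N\cH}$ on $\Psi$. Normal order the rest. The constant is controlled by Proposition~\ref{pro:semi}(b), and the terms conserving $\cN$ by~\eqref{number}. A pair annihilator $Y$ is controlled by~\eqref{Xi}, since the holes live in an area $O(N)$. Finally $\|Y^*\Psi\|^2\le\|Y\Psi\|^2+\|Y^*\Omega\|^2$ and $\|Y^*\Omega\|^2\le CN\|a\|_\infty^2$. This proves~\eqref{curr} and the first case of (1).

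Let $\rho_>(x)=\|\psi_>(x)\Psi\|^2$. The Lieb-Thirring inequality gives $\int(\rho_>+\rho_>^2)\le C\cH$, and normal ordering gives
\begin{equation}\label{dens}
|\rho_\Psi-\rho_\gamma|\le C\Xi+\rho_>,\qquad|\av{\psi^*p_A\psi}-J|\le C\Xi+\sqrt{\rho_>}\,\|p_A\psi_>\Psi\|.
\end{equation}
In the present units $\|J\|_2\le C$ and $\rho_\Psi\le C+2\rho_>$. A field $a(x_j)$ is therefore negligible as soon as $\|a\|_2^2\log N+\int|a|^2\rho_>=o(\cH)$. This covers the second case of (1). In case (2), $\|\rho_\Psi-\rho_\gamma\|_2^2\le C\min(N,\cH\log N)$. Young's inequality gives $\|a\|_2+\|a\|_4^2\le C\ell\sqrt{\cH\log N}$, which is enough. For (3), use $\av{\dG(\one_{\cD^c}+p_A\one_{\cD^c}p_A)}\le C\cH$, which follows from Proposition~\ref{pro:semi}(a).
\end{proof}

\subsection{The kernel of the Fermi sea}

Write $\gamma=\sum_\delta g_\delta$ over $\hb\lesssim\delta\le1$. Here $g_\delta$ is a smooth function of $(h-\mu)/\delta$ supported in $-C\delta\le h-\mu\le0$, except that the last piece is the remainder. With $\tn Y=\sup_u\|Y(\cdot+u,\cdot)\|_2$, we have
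\begin{equation}\label{kern}
\begin{gathered}
\|g_\delta\|_\HS\le C\sqrt{N\delta},\qquad\tn{g_\delta}+\tn{[p_A,g_\delta]}\le C\sqrt N\,\delta,\\
\hb\|[x,g_\delta]\|_\HS+\|[p_A,g_\delta]\|_\HS+\tn{[p_A,g_\delta]}\le C\hb\sqrt{N/\delta}.
\end{gathered}
\end{equation}
The first line follows from Proposition~\ref{pro:semi}(a), and so does the second for the last piece. For the other pieces, divided differences in an eigenbasis of $h$ give
\[
\|(h+C)[Y,g_\delta]\|_\HS\le C\delta^{-1}\|[Y,h]\,\one(-C\delta\le h-\mu\le0)\|_\HS
\]
for self-adjoint $Y$. On low states, $[x,h]=O(1)$ and $[p_A,h]=O(\hb)$. Lastly $\tn Y\le C\|(h+C)Y\|_\HS$, because $(h+C)^{-1}$ maps $L^2$ to $L^\infty$.

Summing over $\delta$, we obtain for $0<s\le1/\hb$
\begin{equation}\label{decay}
\begin{gathered}
\iint|\gamma(x,y)|^2\min\Big(1,\frac{|x-y|^2}{s^2}\Big)\le\frac{CN}s,\\
\|[p_A,\gamma]\|_\HS^2\le CN\hb,\qquad\tn{[p_A,\gamma]}\le C\sqrt N\hb^{2/3}.
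\end{gathered}
\end{equation}
With $k_x=K_s(x-\cdot)$, the first two bounds imply
\begin{equation}\label{zero}
\int\big(\|\gamma^\perp k_x\gamma\|_\HS^2+\|\gamma^\perp k_x\cdot p_A\gamma\|_\HS^2\big)dx\le\frac{CN}{1+s}.
\end{equation}

We shall also use \emph{local convergence}. Fix $x_0$ in the original units, translate by $x_0/\hb$ and gauge away the constant $A(x_0)$. Then $h-\mu\to-\Delta+V(x_0)-\lambda$ in the strong resolvent sense, and the limit has absolutely continuous spectrum. So $f(h-\mu)$ converges strongly if $f$ is bounded and piecewise continuous. Suppose also that $f$ vanishes near $+\infty$. Then $f(h-\mu)$ is uniformly bounded from $L^2$ to $C^{1,1/2}_{\rm loc}$. Its kernel and that of $p_Af(h-\mu)$ therefore converge locally uniformly, and in $L^2$ in the second variable. The same holds for $\gamma$, whose kernel tends to $g_{\rho(x_0)}(u-v)$. Integration over $x_0$ is justified by the decay in Proposition~\ref{pro:semi}(a).

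Finally, write $\psi^*\psi-\rho_\gamma=b+b^*+d$, with
\[
b=\psi_-^*\psi_+,\qquad d=\psi_+^*\psi_+-\psi_-\psi_-^*.
\]
Against divergence free fields we likewise have $\psi^*p_A\psi-J=b'+b'^*+d'$, with $b'=(p_A\psi_-)^*\psi_+$ and $d'=\psi_+^*p_A\psi_+-(p_A\psi_-)\psi_-^*$. By~\eqref{Xi}, and by~\eqref{cc} and~\eqref{number} after normal ordering the square,
\begin{equation}\label{bd}
\int\|b(x)\Psi\|^2dx\le C\cH\log N,\qquad\int\|K_s*d(x)\Psi\|^2dx\le C(1+s)\cH/\hb .
\end{equation}
The same bounds hold for $b'$ and $d'$. The second one requires a sparse state.

\subsection{The quadratic term}

Let $\Psi$ be sparse and $\eta$ small. Write $\cA_j=\cA_j^{\rm uv}+\cA_j^\eta+\cA_j^{\rm ir}$ for the contributions of the scales $s<\eta$, $\eta\le s\le1/\eta$ and $s>1/\eta$. The kernel of $\cA_j^\eta$ converges to $\nabla^\perp w^\eta$, a truncation of $\nabla^\perp w_r$, with $w^\eta\in C_c^\infty$ radial and $w^\eta=0$ if $r=\infty$. Let $d\mathfrak m$ be the measure $(2\pi)^{-6}dx_0\,dp\,dk\,dk'$, restricted for each $x_0$ to the set $\mathcal P$ of the density $\rho(x_0)$.

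\begin{lemma}[\textbf{Quadratic term}]\label{lem:quad}\mbox{}\\
We have $\sum_j(\|\cA_j^{\rm uv}\Psi\|^2+\|\cA_j^{\rm ir}\Psi\|^2)\le(C\eta+o(1))\cH$ and
\begin{equation}\label{w2}
\sum_j\|\cA_j^\eta\Psi\|^2=\frac{\beta^2}2\int|k\cdot k'|\big(\hat w^\eta(k)-\hat w^\eta(k')\big)^2d\mathfrak m+o(\cH).
\end{equation}
\end{lemma}

\begin{proof}
Let $n(x,s)$ count the particles within $s$ of $x$. For the scales $s\le1/\eta$, the subtracted field $\theta\sum_sK_s*\rho_\gamma$ is negligible. This follows from Proposition~\ref{pro:semi}(c), since $K_s$ is odd and $\rho$ is Lipschitz. We omit it for these scales.

\medskip\noindent\textbf{Small scales.}
By~\eqref{hardy}, we must bound $\theta^2\int\|n(x,2\eta)\nabla\psi(x)\Psi\|^2dx$. By sparseness, the high part is at most $C(\eta^2+\hb^{1/2})\cH$. An annihilation operator lowers $n(x,2\eta)$ by $0$ or $1$, so $\|n(x,2\eta)\nabla\psi_<(x)\Psi\|\le C\|n(x,2\eta)\Psi\|$. By~\eqref{pairs}, $\int\|n(x,2\eta)\Psi\|^2dx\le C\eta^2N\cH$. In total we get $C(\eta^2+\hb^{1/2})\cH$, for any $\eta\le1$.

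\medskip\noindent\textbf{Large scales.}
Let $s\ge1$ and $Y_x=K_s*(b+b^*+d)(x)$. The squared norm of the scale $s$ is $\theta^2\int\|Y_x\psi(x)\Psi\|^2dx$. On sparse configurations $|Y_x|^2\le C(\hb s)^{-1}(n(x,2s)+s^2)$, so the high part is at most $C\hb s\cH$ by~\eqref{hh}. For the low part, $\int\|[Y_x,\psi_<(x)]\|^2dx\le CN/s^2$. Moreover $\int\|Y_x\Psi\|^2dx\le Cs\cH/\hb+CN/s$, by~\eqref{bd} and~\eqref{zero}. The scale $s$ therefore has norm at most $C(\sqrt{\hb s}+s^{-1/2})\sqrt\cH$. Sum over $1/\eta<s\le\ell/\hb$.

\medskip\noindent\textbf{Intermediate scales.}
Here we test the two- and three-particle densities against bounded functions of bounded range. On that range,
\[
\iiint\|\psi_+(x)\psi'(y)\psi''(z)\Psi\|^2\le C\cH/\hb\qquad\text{for }\psi',\psi''\in\{\psi_+,\psi_-\}.
\]
Indeed, with at most one high factor we use~\eqref{number}, with two we use~\eqref{hh}, and with three we use sparseness as well. By Wick's theorem and~\eqref{number}, $\|\psi_-(x)\psi_-(y)\psi_-(z)\Psi\|^2$ differs from its value in $\Omega$ by $O(\cH/\hb)$ in $L^1$ on that range. The same holds for two particles. As $\theta^2=O(1/N)$, we may replace $\Psi$ by $\Omega$ at a cost $o(\cH)$.

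Local convergence now reduces the computation to a homogeneous Fermi sea $\Omega_0$, which we take on a large torus. Let $\bH_0$ be its excitation energy and $W=\sum_{j<l}w^\eta(x_j-x_l)$. Then $\sum_j\|(\nabla_j^\perp W)\Omega_0\|^2=\av{W\Omega_0,\bH_0W\Omega_0}$. The operator $W$ excites the pair $(p,p+k+k')$ to $(p+k,p+k')$, with amplitude $\hat w^\eta(k)-\hat w^\eta(k')$ and energy $2|k\cdot k'|$. Each excitation is counted four times in $\mathcal P$. The infinite volume limit gives~\eqref{w2}.
\end{proof}

\subsection{The linear term}

Define
\[
Q_s=2\theta\iint K_s(x-y)\cdot b'(x)^*b(y)^*\,dx\,dy .
\]
Let $Q_{s,\delta}$ be its part in which the largest of the four energies $|h-\mu|$ lies in the shell $\delta$, where now $\delta$ may be arbitrarily large. Set $Q=\sum_{\eta\le s,\delta\le1/\eta}Q_{s,\delta}$.

\begin{lemma}[\textbf{Linear term}]\label{lem:lin}\mbox{}\\
There is $c>0$ such that, for sparse $\Psi$,
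\[
\Big|2\Re\sum_j\av{p_{A,j}\Psi,\cA_j\Psi}-\av{Q+Q^*}+\beta\int B\,\mathcal X_r(\rho)\,dx_0\Big|\le(C\eta^c+o(1))\cH .
\]
\end{lemma}

\begin{proof}
We first discard the scales $s<N^{-10}$. By the previous proof their field has norm at most $C\hb^{1/4}\sqrt\cH$, which disposes of the high part of $p_{A,j}\Psi$. For the low part, use Cauchy-Schwarz, \eqref{hardy} and $\iint_{|x-y|\le2N^{-10}}\|p_A\psi_<(x)\psi(y)\Psi\|^2\le CN^{-19}$.

There remain $O(\log N)$ scales. For each of them we normal order
\[
2\theta\iint K_s(x-y)\cdot\psi^*(x)\big(\psi^*(y)\psi(y)-\rho_\gamma(y)\big)p_A\psi(x)\,dx\,dy .
\]
The contraction at $y$ cancels $\rho_\gamma$. The other terms are as follows.

\medskip\noindent\textbf{The constant.}
Since $K_s$ is odd, it equals $-\theta\,\mathfrak x_s(\gamma,\gamma)$, where
\[
\mathfrak x_s(Y,Z)=\iint K_s(x-y)\cdot\overline{Y(x,y)}\,[p_A,Z](x,y)\,dx\,dy .
\]
This form is Hermitian, because $[p_A,\cdot]$ is symmetric and commutes with multiplication by $K_s(x-y)$. For $\delta'\le\delta$, \eqref{kern} gives
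\[
|\theta\,\mathfrak x_s(g_{\delta'},g_\delta)|\le C\sqrt{\delta'/\delta}\,\min\big(s\sqrt{\delta'},1/s\big),
\]
which is summable over all $s,\delta,\delta'$. We may thus pass to the limit term by term. Use the variables $x_0=\hb(x+y)/2$ and $u=x-y$, and remove from the kernels the phase given by the integral of $A$ along $[y,x]$. Then $[p_A,\cdot]$ acts as $\hb(-i\nabla_{x_0}+\bar Bu^\perp)$, with $\bar B$ the mean of $\curl A$ on that segment. By local convergence and~\eqref{kern}, the factor $K_sg_{\delta'}$ converges strongly in $L^2(dx_0\,du)$, and $\hb^{-1}[p_A,g_\delta]$ converges weakly. The limits of the $g_\delta$ are real and even in $u$, so the term $\nabla_{x_0}$ drops out. As $u^\perp\cdot\nabla^\perp w_r(u)=m(|u|/r)$, the constants add up to $-\beta\int B\,\mathcal X_r(\rho)+o(1)$.

\medskip\noindent\textbf{One-body terms.}
The direct term is the potential $-2\theta K*J$, tested against $\rho_\Psi-\rho_\gamma$. Its $L^2$ and $L^\infty$ norms are $O(\ell)$, so it contributes $o(\cH)$ by~\eqref{dens}. The exchange term is $-2\theta\Re\,\mathfrak x_s(\gamma_\Psi-\gamma,\gamma)$. We have $\|\gamma_\Psi-\gamma\|_\HS^2\le\av\cN$. By~\eqref{number} and~\eqref{decay}, this term is at most
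\[
C\hb\av\cN^{1/2}\tn{[p_A,\gamma]}\le C\hb^{1/6}\cH .
\]

\medskip\noindent\textbf{Mixed quartic terms.}
The products $b'^*b$, $b'^*d$, $b^*d'$ and their adjoints are estimated by~\eqref{bd}. In the normal ordered product of $d'$ and $d$, only one side contains $p_A$, and we use the two lines of~\eqref{cc}. Each term is at most $C\sqrt{\hb(1+s)\log N}\,\cH\le C\sqrt{\ell\log N}\,\cH$.

\medskip\noindent\textbf{The terms $Q_s+Q_s^*$.}
The operator $Q_{s,\delta}$ is a sum of four terms, each with one factor in the shell $\delta$ and three factors of no higher energy. Let the adjoint of the first act on the bra, which gives $C\sqrt{\cH/\delta}$ in $L^2$. Estimate one of the remaining hole factors in $L^2$, and the last two factors in norm, using~\eqref{heat} for large $\delta$. This gives
\[
|\av{Q_{s,\delta}}|\le Cs\min(\delta,1)\,\cH .
\]
Alternatively, let the whole pair $b$ or $b'$ containing that factor act on the bra, which gives $C\sqrt{\cH/(1+\delta)}$. Estimate the other pair by~\eqref{bd} and~\eqref{zero}, which are unaffected by the energy cutoffs. This gives
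\[
|\av{Q_{s,\delta}}|\le C(1+\delta)^{-1/2}\big((1+s)^{-1/2}+\hb s\sqrt{\log N}\big)\cH .
\]
The terms with $\hb s$ sum to $o(\cH)$. For the rest, take the geometric mean of the two bounds with weights $1/4$ and $3/4$. The result decays like a power of $s$ and of $\delta$, both at $0$ and at $\infty$. The terms not included in $Q$ therefore sum to at most $(C\eta^c+o(1))\cH$.
\end{proof}

\subsection{The unitary transformation}

\begin{proof}[Proof of Proposition~\ref{pro:short}]
Fix $\eta$, on which constants may now depend. Let
\[
\bB=\int_0^\infty e^{-t\bH}Qe^{t\bH}dt,\qquad\text{so that}\qquad[\bH,\bB]=Q .
\]
Both $Q$ and $\bB$ have the form $\theta\int c^*(f_z^1)\cdots c^*(f_z^4)\,d\nu(z)$, where
\begin{equation}\label{bessel}
\|f_z^i\|\le C,\qquad\int|f_z^i\rangle\langle f_z^i|\,d\nu\le C,\qquad\int\|f_z^i\|^2d\nu\le CN .
\end{equation}
For $Q$, $z=(x,y)$ with $|x-y|\le2/\eta$. For $\bB$ we include $t$, with the weight $e^{-\eta t/2}dt$. This is possible because one factor has energy at least $\eta/2$.

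Let $Y,Z\in\{Q,\bB\}$ and normal order $[Y^*,Z]$. The constant is $\av{Y\Omega,Z\Omega}=O(1)$. Every other term has the form $\theta^2\iint\mathcal K(z,z')M_{z'}^*M_z'$, with $M,M'$ non-empty products of annihilators and $\mathcal K$ a product of Gram kernels $\av{f_z^i,f_{z'}^j}$. The kernel $\mathcal K$ is bounded on $L^2(\nu)$: by~\eqref{bessel} for one factor, and by Schur's test for several. Also $\int\|M_z\Psi\|^2d\nu\le C\av\cN$. Hence
\begin{equation}\label{comm}
\big|\av{[Y^*,Z]}-\av{Y\Omega,Z\Omega}\big|\le C\hb^2\av\cN\le C\hb\cH .
\end{equation}
Next, let the factor of highest energy in $Y^*$ act on $\Psi$, and use Cauchy-Schwarz with the last bound of~\eqref{bessel}. This gives $\|Y^*\Psi\|^2\le C\cH$, and then $\|Y\Psi\|^2\le C\cH$ by~\eqref{comm}.

Set $U_t=e^{t(\bB^*-\bB)}$ and $U=U_1$. Since $[\bH,\bB^*-\bB]=-Q-Q^*$, Gr\"onwall's lemma gives~\eqref{Ubound}. Furthermore
\[
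\frac d{dt}U_t^*\big(\bH+t(Q+Q^*)\big)U_t=t\,U_t^*[Q+Q^*,\bB^*-\bB]U_t .
\]
By~\eqref{comm}, $U\bH U^*=\bH+Q+Q^*+e+O(\hb)(\bH+1)$ with $e=\av{\bB\Omega,Q\Omega}$.

The commutator $[\dG(f),\bB^*-\bB]$ is a sum of quartic terms in which one orbital is multiplied by $f$. They still obey~\eqref{bessel}, up to a factor $\|f\|_\infty$. After normal ordering, monomials ending with an annihilator are estimated as $Y^*$ was, and the others as $Y$ was. We get the bound $C\|f\|_\infty\av{\cN+1}^{1/2}$, and~\eqref{Uf} follows from~\eqref{number}.

It remains to compute $e=\int_0^\infty\av{Q\Omega,e^{-t\bH}Q\Omega}dt$. By Wick's theorem, the integrand is a sum of integrals of two kernels $K_s(x-y)$, $K_{s'}(x'-y')$ against four kernels of functions of $h$, possibly with a factor $p_A$, joining $\{x,y\}$ to $\{x',y'\}$. The latter are bounded and, for fixed $x_0=\hb x$, converge in $L^2$ by local convergence. We may thus compute in the homogeneous gas. There the pair interaction is $2\theta\nabla^\perp w^\eta(x_1-x_2)\cdot(p_1-p_2)$. Its antisymmetrized amplitude has modulus $2|\theta\,k\wedge k'|\,|\hat w^\eta(k)+\hat w^\eta(k')|$, so
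\begin{equation}\label{e2}
e\to\beta^2\int\frac{(k\wedge k')^2(\hat w^\eta(k)+\hat w^\eta(k'))^2}{2|k\cdot k'|}\,d\mathfrak m,
\end{equation}
the integral being restricted to excitations whose largest energy lies in $(\eta/2,1/\eta]$.

As $\eta\to0$, $\hat w^\eta\to\hat w_r$ pointwise, with $|\hat w^\eta|+|k||\nabla\hat w^\eta|\le C|k|^{-2}$. By dominated convergence (Appendix~\ref{app:C}), the main term of~\eqref{w2} minus~\eqref{e2} tends to $\beta^2\int\mathcal C_r(\rho)$, and both stay bounded. Lemmas~\ref{lem:quad} and~\ref{lem:lin} now give the first part of~\eqref{coer}, and~\eqref{short} for $\eta$ small enough. The second part of~\eqref{coer} follows from~\eqref{short} with $\tau=1/4$ and from $|\av Q|\le C\sqrt\cH$.
\end{proof}

\section{Energy upper bound}\label{sec:upper}

We return to the original units.

\subsection{The average-field energy}

First take $\xi=0$ and $\gt=\gamma$ in~\eqref{splitH}. By~\eqref{astar} and Proposition~\ref{pro:semi}(b), $\Eaf\le\Tr h\gamma+C$. In the aperiodic case, $F[\rho_\gamma/N]=o(\hb)$ pointwise by (c) and (e). Dominated convergence then gives $\Eaf\le\Tr h\gamma+o(1)$.

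Conversely, let $\cE[\gt]\le\Eaf+\hb$. From now on in this section, choose $\xi=\sum_mc_m[\rho_{\gt}/N]e_m$. It is admissible by Proposition~\ref{pro:rough} and~\eqref{adm}. By Lemma~\ref{lem:neg}, all fields added to $p_A$ in~\eqref{splitH} are negligible. Thus $\cE[\gt]=\Tr h\gt+o(1)(1+\Tr h(\gt-\gamma))$. By Proposition~\ref{pro:semi}(d),
\begin{equation}\label{hartree}
0\le\Tr h(\gt-\gamma)\le C,\qquad\Eaf=\Tr h\gt+o(1).
\end{equation}
Together with (d) and (e), these bounds show that
\begin{equation}\label{Eaf}
\Eaf=N\eTF+O(1),\qquad\text{and}\qquad\Eaf=N\eTF+\esc+o(1)\quad\text{in the aperiodic case}.
\end{equation}

\subsection{A correlated trial state}

\begin{proposition}[\textbf{Energy upper bound}]\label{pro:upper}\mbox{}\\
We have $E^R(N)\le\Eaf+\exc+o(1)$.
\end{proposition}

\begin{proof}
By Lieb's theorem~\cite{Lieb}, there is a mixed $N$-fermion state $\omega$ with density matrix $\gt$ whose pair density is at most $\rho_{\gt}(x)\rho_{\gt}(y)-|\gt(x,y)|^2$. For $f\ge0$, the variance of $\dG(f)$ in $\omega$ is then at most
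\[
\Tr f\gt f(1-\gt)\le C\|f\|_\infty^2\av\cN_\omega+C\|[f,\gamma]\|_\HS^2 .
\]
Set $Y_k=\sum_je^{-ik\cdot x_j}-\int e^{-ik\cdot x}\rho_{\gt}$. By~\eqref{hartree}, \eqref{number} and~\eqref{decay},
\begin{equation}\label{var}
\av{|Y_k|^2}\le C(1+|k|)/\hb
\end{equation}
in the state $\omega$. Fix $\tau<1/4$. By~\eqref{Uf}, the same bound holds in $\omega_1=U\omega U^*$.

We have $\av\bH_{\omega_1}\le C_\tau$. The IMS formula and Lemma~\ref{lem:sparse} give
\[
\av{\Theta_1^2}_{\omega_1}=O(1/N),\qquad\av{\Theta_0\bH\Theta_0}_{\omega_1}\le\av\bH_{\omega_1}+o(1).
\]
Our trial state $\omega_2$ is $\Theta_0\omega_1\Theta_0$, normalized. It is sparse and satisfies~\eqref{var}. By~\eqref{Ubound}, the expectations of $Q$ in $\omega_1$ and $\omega_2$ differ by $o(1)$. Hence $\av{U\dG(h)U^*}_{\omega_2}\le\Tr h\gt+o(1)$. Now~\eqref{short} and~\eqref{coer} show that $\cH\le C$ in $\omega_2$, with $C$ independent of $\tau$, and
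\[
\av{H^{\rm sr}}_{\omega_2}\le\Eaf+\exc+C\tau+o(1).
\]

The other fields in~\eqref{split} are $a_*$ and $F'[\rho_{\gt}/N]$, which are negligible, and
\[
F[\Emp]-F[\rho_{\gt}/N]=\frac\beta N\int\hat G(k)e^{ik\cdot x}Y_k\frac{dk}{(2\pi)^2}.
\]
Here $\int|\hat G|(1+|k|)\le C\ell^{-2}$. By~\eqref{var}, the square of the last field contributes $O(\hb\ell^{-4})$. By~\eqref{var} and~\eqref{curr}, its product with $p_A$ contributes $O(\ell^{-2}\sqrt{\hb\log N})$. It is negligible as well, and we let $\tau\to0$.
\end{proof}

\section{Energy lower bound: mean-field limit}\label{sec:lower}

\subsection{Freezing the long-range field}

Let $\Psi$ have energy at most $E^R(N)+\hb$. By Section~\ref{sec:upper}, this is at most $N\eTF+C$. We localize first with $\Theta_0,\Theta_1$, and then with a partition of unity in the variable $d(\Emp)/\hb^{1/20}$. The IMS errors are $o(1)$. By Lemma~\ref{lem:sparse} and Proposition~\ref{pro:rough}, the piece carried by $\Theta_1$ and the piece with $d(\Emp)\ge\hb^{1/20}$ have energy at least $N\eTF+cN\hb^{1/10}$. We may therefore assume that $\Psi$ is sparse, is supported in $\{d(\Emp)\le2\hb^{1/20}\}$, and has energy $E^R(N)+o(1)$.

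Let $\varphi\in C_c^\infty(-1,1)$ be real, even and normalized in $L^2$, and let $\sigma=\hb^{3/2}$. For $y=(y_m)$, put
\[
\Psi_y=\Psi\prod_m\frac1{\sqrt\sigma}\,\varphi\Big(\frac{y_m-c_m[\Emp]}\sigma\Big),\qquad
D_j^y=D_j+\sum_m\big(y_m-c_m[\Emp]\big)e_m(x_j).
\]
Then $\int|\Psi_y|^2dy=|\Psi|^2$. In $\int\|D_j^y\Psi_y\|^2dy$ the cross terms vanish, because $\varphi$ is real and $\int t\varphi^2=\int\varphi\varphi'=0$. Therefore
\[
\sum_j\Big(\int\|D_j^y\Psi_y\|^2dy-\|D_j\Psi\|^2\Big)\le CN\sigma^2\ell^{-4}+\frac{C\hb^2}{N\sigma^2\ell^8}\le C\hb\ell^{-8}=o(1).
\]
We can thus choose $y$ such that $\Psi_y\ne0$ and, after normalization,
\begin{equation}\label{frozen}
\sum_j\big(\|D_j^y\Psi_y\|^2+\av{V(x_j)}_{\Psi_y}\big)\le E^R(N)+o(1).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{adm}, $\xi=\sum_my_me_m$ is admissible. For this choice, \eqref{split} gives
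\[
D_j^y=p_{A,j}+\cA_j+(a_*+F'[\Emp])(x_j).
\]
The last two fields are negligible. So~\eqref{frozen} and~\eqref{coer} imply that $\cH\le C$ in the state $\Psi_y$. Fix $\tau>0$, and let $\gt$ be the density matrix of $U^*\Psi_y$. By~\eqref{short},
\[
E^R(N)\ge\Tr h\gt+\exc-C\tau-o(1).
\]

On the support of $\Psi_y$ we have $|c_m[\Emp]-y_m|\le\sigma$. Together with~\eqref{Uf}, this gives
\[
F[\rho_{\gt}/N]-\xi=\av{F'[\Emp]}_{\Psi_y}+O(\hb^{3/2}\ell^{-4})
\]
uniformly in $\R^2$. Moreover $\Tr h(\gt-\gamma)\le C_\tau$ by~\eqref{Ubound}, and $\|\rho_{\gt}\|_2\le CN$ by the Lieb-Thirring inequality. By Lemma~\ref{lem:neg}, all fields added to $p_A$ in~\eqref{splitH} are negligible. Hence $\Tr h\gt=\cE[\gt]+o(1)\ge\Eaf+o(1)$.

Letting $\tau\to0$ and using Proposition~\ref{pro:upper}, we obtain $E^R(N)=\Eaf+\exc+o(1)$. This is (ii), and (iii) follows from~\eqref{Eaf}. We also see that $E^R(N)-N\eTF$ is bounded along every sequence for which $R$ and $R/\hb$ converge. For fixed $N$ it is bounded uniformly in $R$, by~\eqref{hardy}. This proves (i).
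\end{proof}

\appendix

\section{The short-time parametrix}\label{app:par}

For $k=0,1$, let $\cS^k$ denote families of smooth functions with $|\partial^\nu f|\le C_\nu\eps^{-(|\nu|-k)_+}$ locally. We use the same symbol for a member of the class. Both $A$ and $B_\hb=\curl A$ belong to $\cS^1$. This class is stable under composition and under the implicit function theorem, as repeated differentiation shows.

Let $y$ stay in a compact set, $|x-y|\le2$ and $|t|\le t_0$, with $t_0$ small. The classical path from $y$ to $x$ in time $t$, parametrized by $\sigma\in[0,1]$, solves
\begin{equation}\label{path}
X''=2tB_\hb(X)X'^\perp-2t^2\nabla V(X),\qquad X(0)=y,\quad X(1)=x .
\end{equation}
By contraction, $X=y+\sigma(x-y)+t\cS^1$ as a function of $(t,x,y)$ with values in $C^1[0,1]$. The action is $S=|x-y|^2/4t-\int_y^xA+t\cS^1$. It satisfies $\nabla_xS+A=v/2t$ and $\partial_tS+|v|^2/4t^2+V=0$, where
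\[
v=X'(1)=x-y+tv_1,\qquad v_1=\int_0^1\sigma\big(2B_\hb(X)X'^\perp-2t\nabla V(X)\big)d\sigma\in\cS^1 .
\]
Integrate the transport equations
\[
\big(\partial_t+t^{-1}v\cdot\nabla_x+\tfrac12\dv_xv_1\big)a_j=i\Delta_xa_{j-1},\qquad a_{-1}=0,\quad a_j|_{t=0}=\delta_{j0},
\]
along the paths. This gives $a_0\in1+t\cS^0$ and $a_j\in t^{j+1}\eps^{-2j}\cS^0$ for $j\ge1$. With $a=\sum_{j\le j_0}\hb^ja_j$ and $j_0$ large, set
\[
E(t,x,y)=\frac{\zeta(x-y)}{4\pi i\hb t}\,e^{iS/\hb}a .
\]
This is the free propagator $(2\pi\hb)^{-2}\int e^{i((x-y)\cdot p-t|p|^2)/\hb}dp$ times a smooth function. It is therefore smooth in $(x,y)$ as a distribution in $t$. On the diagonal, $1/t$ is to be read as $1/(t-i0)$.

\begin{lemma}[\textbf{Smoothed spectral function}]\label{lem:par}\mbox{}\\
Let $\hat f\in C_c^\infty(-t_0,t_0)$ and $\min V-1\le\mu'\le\lambda+1$. Then, in $C^1_{\rm loc}$,
\[
f\Big(\frac{\mu'-h}\hb\Big)(\cdot,y)=\frac1{2\pi}\int\hat f(t)e^{it\mu'/\hb}E(t,\cdot,y)\,dt+O(\hb^{12}).
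\]
\end{lemma}

\begin{proof}
We call an error small if it is $O(\hb^n)$, with $n\to\infty$ as $j_0\to\infty$. We have $E(0)=\delta_y$ and $(i\hb\partial_t-h)E=\mathcal R+\text{small}$. The term $\mathcal R=e^{iS/\hb}t^{-2}\cS^0$ comes from $\zeta$ and is supported in $|x-y|\ge1$. There $-\partial_tS=|v|^2/4t^2+V\ge c/t^2$, which exceeds $2|\lambda|+6$ if $t_0$ is small.

Let $I$ be the integral in the statement. By non-stationary phase in $t$, the contribution of $\mathcal R$ to such an integral is small with all its derivatives. So $(h-\mu')^kI$ is, up to a small error, the same integral with $\hat f$ replaced by $(-i\hb\partial_t)^k\hat f$. It is $O(\hb^{k-C})$. Hence the components of both sides of the formula on $\{h>\lambda+2\}$ are small in the domain of $h^2$.

Now let $hu=eu$ with $\|u\|=1$ and $e\le\lambda+2$. Dividing repeatedly by $|v|^2/4t^2+V-e$, with a gain $t\hb/\eps$ at each step, we write $\mathcal R=(h-e)(e^{iS/\hb}c)+\text{small}$. Thus $\av{u,\mathcal R}$ is small, and $\av{u,E(t)}=e^{-ite/\hb}\overline{u(y)}+\text{small}$. There are $O(N)$ such eigenfunctions, and elliptic regularity concludes the proof.
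\end{proof}

We next compute on the diagonal, where we write $S(t,x,x)=-t\Phi(t,x)$. For $x=y$, put $X=x+t^2Y$. Equation~\eqref{path} becomes a linear problem for $Y$, with coefficients in $\cS^1$ and source $-2\nabla V(x)$. Hence $v_1(t,x,x)=-t(1+tM)\nabla V(x)$ with a matrix $M\in\cS^1$, and
\begin{equation}\label{energy}
\partial_t(t\Phi)=V+\frac{t^2}4\big|(1+tM)\nabla V\big|^2 .
\end{equation}
So $\Phi=V+t^2\nabla V\cdot M_1\nabla V$, with $M_1\in\frac1{12}+t\cS^1$. For a matrix $M_2$, Taylor's formula gives
\[
V(x+t^2M_2\nabla V)=V+t^2\nabla V\cdot(M_2+t^2M_2^TLM_2)\nabla V,
\]
where $L$ is a weighted mean of the Hessian of $V$. We solve $M_2+t^2M_2^TLM_2=M_1$ by the implicit function theorem, a device due to Tougeron. This yields a diffeomorphism $\kappa_t$ with
\begin{equation}\label{kappa}
\Phi(t,x)=V(\kappa_t(x)),\qquad\kappa_t(x)=x+\frac{t^2}{12}\nabla V(x)+t^3\cS^1 .
\end{equation}
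Critical points of $V$ therefore need no special treatment.

Finally, suppose $|t'|\le|t|$ and $|x-y|\le Ct^2$. The path of duration $t'$ has $X'=O(t^2)$, $\partial_xX=\sigma+O(t)$ and $\partial_xX'=1+t'(2\sigma-1)B_\hb(y)\mathsf J+O(t^2)$, where $\mathsf Ju=u^\perp$. Hence $\dv_xv_1=-\frac23t'(B_\hb^2+\Delta V)(y)+O(t^2)$. Integrating along the closed path, we get
\begin{equation}\label{adiag}
a(t,x,x)=1+\frac{t^2}6(B_\hb^2+\Delta V)(x)+O(t^3)+\hb\eps^{-2}t^2\cS^0 .
\end{equation}

\section{The correlation energy of ideal anyons}\label{app:C}

By scaling we take $k_F=1$. Fix $k=(\kappa,0)$. The set $\mathcal P$ is parametrized by $a=p+k/2$ and $b=-k'-a$, which range independently over the lune $L=\{|a-k/2|\le1<|a+k/2|\}$. We have $|k\cdot k'|=\kappa(a_1+b_1)$ and
\[
\frac1{a_1+b_1}=\frac1\pi\int_\R\frac{a_1}{a_1^2+\nu^2}\,\frac{b_1}{b_1^2+\nu^2}\,d\nu .
\]
Write $\kappa/2+i\nu=(\omega+1/\omega)/2$, with $\omega=te^{i\phi}$, $0<t<1$ and $|\phi|<\pi/2$. A function that is odd in $a_1$ has the same integral over $L$ as over the disc $|a-k/2|\le1$. Hence $\int_La_1=\pi\kappa/2$, and the Cauchy transforms of $(1-x^2)^{1/2}$ and $(1-x^2)^{3/2}$ give
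\[
P_0:=\int_L\frac{a_1\,da}{a_1^2+\nu^2}=2\pi\Re\omega,\qquad
P_2:=\int_L\frac{a_1a_2^2\,da}{a_1^2+\nu^2}=\frac\pi6\Re(3\omega-\omega^3).
\]
In particular $P_0\le C\kappa/(1+\nu^2)$, so that $\iint_{L\times L}|k\cdot k'|^{-1}\le C\kappa$.

Suppose that $\hat w$ is even and $|\hat w|+|k||\nabla\hat w|\le C|k|^{-2}$. For bounded $k,k'$, each of the two terms in~\eqref{Cr} is at most $C(|k|^{-2}+|k'|^{-2})/|k\cdot k'|$, which is integrable by the above. For large $k$ they are $O(|k|^{-4})$, since $|k+k'|\le2$. This is the domination used in Section~\ref{sec:short}.

Now let $r=0$ and $z=k'/k\in\mathbb C$. The numerator in~\eqref{Cr} equals $4\pi^2\Re(z-1/z)^2$. Using the symmetry $k\leftrightarrow k'$ and $|L|=\pi^{-1}\int P_0\,d\nu$, we find
\[
\mathcal C_0=\frac1{(2\pi)^4}\int_{\mathcal P}\frac{\Re z^2-1}{|k\cdot k'|}
=\lim_{\Lambda\to\infty}\frac1{8\pi^4}\int_0^\Lambda\frac{d\kappa}{\kappa^2}\int_\R P_0\big(\pi\kappa-2P_2-\kappa^2P_0\big)d\nu .
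\]
Let $c=\cos\phi$ and $T=t+1/t$. Then $\kappa=Tc$ and $d\kappa\,d\nu=(T^2-4c^2)\,dt\,d\phi/2t$. Thus
\[
\mathcal C_0=\lim_{\Lambda\to\infty}\frac1{8\pi^2}\iint_{Tc\le\Lambda}\mathcal I\,dt\,d\phi,\qquad
\mathcal I=\Big(1-\frac{4c^2}{T^2}\Big)\Big(\frac1t-t^3+\Big(\frac43t^3-2tT^2\Big)c^2\Big).
\]
The function $\mathcal I+t^{-1}\cos2\phi$ is bounded. Its mean over $\phi$ is $t-\frac43t^3-2t(1+t^2)^{-2}$, so its integral is $-\pi/3$. The domain is $t\ge(1+o(1))c/\Lambda$. The term $-t^{-1}\cos2\phi$ therefore contributes $\int_{-\pi/2}^{\pi/2}\cos2\phi\,\log\cos\phi\,d\phi=\pi/2$. We conclude that $\mathcal C_0=1/(48\pi)$ at $\varrho=1/(4\pi)$, which is~\eqref{ideal}.

\section{Aperiodicity in the harmonic trap}\label{app:harm}

Let $V=|x|^2$, $A_e=0$ and $\beta\ne0$. Then $\lambda=\sqrt8$, $\eTF=2\lambda/3$, $\int\rho^2=\lambda/6\pi$, and $B=\frac\beta2(\lambda-|x|^2)$ on $\Sigma$. Rotations act freely on $\Sigma$. The quotient is an analytic sphere, on which the conserved angular momentum $\mathcal L$ is analytic. Its critical points are the circular orbits.

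A circular orbit with angular velocity $\omega=\pm2\sqrt y$ satisfies $\omega^2=4+2B\omega$ and $(1+y)|x|^2=\lambda$. Equivalently,
\[
(y^2-1)\,y^{-3/2}=\pm\beta\lambda/2 .
\]
The left side is increasing, so there is exactly one such orbit for each sign. Its squared radial frequency is $4B^2+16+2\omega\,x\cdot\nabla B=\omega^2+48/\omega^2>0$. The ratio of the angular to the radial frequency is $\pm\nu_\pm$, with $\nu=y/\sqrt{y^2+3}\in(0,1)\setminus\{1/2\}$.

All other level sets of $\mathcal L$ are thus single closed orbits of the reduced flow. The angle of rotation over one period is an analytic function of $\mathcal L$ with values in $\R/2\pi\mathbb Z$. Its limits at the two ends are $\pm2\pi\nu_\pm$. If it were constant, we would have $\nu_++\nu_-=1$. Taking fourth powers in the equation for $y$, the larger ratio $\nu>1/2$ would satisfy
\[
\big((2\nu+1)(1-\nu)\big)^4(1-\nu)(2-\nu)=\big((3-2\nu)\nu\big)^4\nu(1+\nu).
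\]
This is impossible, since $(2\nu+1)(1-\nu)<(3-2\nu)\nu$ and $(1-\nu)(2-\nu)<\nu(1+\nu)$. The angle is therefore a rational multiple of $2\pi$ for only countably many values of $\mathcal L$, and the flow is aperiodic. The formula of Remark~\ref{rem:harm} now follows from Theorem~\ref{main}(iii) and~\eqref{ideal}.

\end{document}
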